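\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\G}{\Gamma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\st}{st}

\title{Aperiodic flats and property T in triangle polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that flat closing fails for triangle groups. We construct a CAT(0) complex of dimension 2 with equilateral faces, and a group acting on it freely and cocompactly, such that the complex contains flats while the group contains no copy of $\Z^2$.

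The group has Kazhdan's property T and polynomial branching, and every flat has trivial stabilizer. This answers a question of Barr\'e and Pichot within the class of polyhedra that they introduced, and gives a non-hyperbolic C(3)--T(6) group without $\Z^2$. The proof rests on a finite complex each of whose flats is a rescaled copy of another of its flats.
\end{abstract}

\maketitle

We take up the following themes, in this order.
\begin{itemize}
\item[A)] Flats and free abelian subgroups in triangle groups;
\item[B)] Complexes described by variables and equations;
\item[C)] Hiding variables in hexagons, and the affine plane;
\item[D)] A complex which simulates itself;
\item[E)] Polynomial branching and property T.
\end{itemize}

\section{Introduction and statement of the results}

\subsection{Triangle polyhedra and their flats}
Following Barr\'e and Pichot \cite{BP}, we call \emph{triangle polyhedron} a CAT(0) simplicial complex of dimension 2 with equilateral faces, connected links and no boundary. A \emph{flat} is an isometrically embedded Euclidean plane. Let $\G$ act freely and cocompactly on such a polyhedron. Then $\G$ is hyperbolic if and only if there is no flat, and every subgroup $\Z^2$ of $\G$ preserves a flat \cite[III.H.1.5 and II.7.1]{BH}.

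\begin{question}\label{q}
If the polyhedron contains a flat, does $\G$ contain $\Z^2$?
\end{question}

This is the equilateral case of Gromov's flat closing problem \cite[6.B$_3$]{Gro}; see also \cite[Q~1.1]{Best}. The problem is posed for complexes of dimension 2 in \cite[Section 4.3]{BP}, where it is presented as the original reason for studying triangle polyhedra of rank $7/4$. A subgroup $\Z^2$ is found there for each of the thirteen orientable complexes of that rank with one vertex. The same authors report in \cite{BP2} that the question remains open for groups of intermediate rank.

The answer is known to be positive at both ends of their scale of ranks. It is positive when flats are isolated \cite{HK}, and it is positive for buildings \cite{BB,CC}. Next to isolated flats on this scale comes \emph{polynomial branching}. This means that the number of flat equilateral triangles having a given simplicial geodesic segment as base is bounded by a polynomial in the length of the segment.

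\subsection{Earlier work}
Flat closing holds for closed analytic manifolds of non-positive curvature \cite{BaSch}, and for cube complexes under a condition on facing triples \cite{SW}. In the other direction, Wise \cite{Wise} found a square complex with a flat which is not a limit of periodic flats. Kari and Papasoglu \cite{KP} built a non-positively curved square complex from an aperiodic set of tiles. In their example the flats which respect the orientation of the tiles are aperiodic, but there are periodic flats in which tiles alternate with mirror images of tiles.

Italiano, Martelli and Migliorini \cite{IMM} constructed a non-hyperbolic group with a finite classifying space and no Baumslag--Solitar subgroup. Martelli \cite{Mar} then obtained a compact locally CAT(0) space whose fundamental group is not hyperbolic and contains no $\Z^2$. This settles Gromov's problem in its general form, and it is the closest result to ours. These examples have dimension 4 and come from hyperbolic 5-manifolds which fiber over the circle. They do not bear on Question~\ref{q}.

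\subsection{The main result}

\begin{theorem}\label{main}
There exist a triangle polyhedron $Y$ and a group $\G$ acting freely and cocompactly on $Y$ such that:
\begin{enumerate}
\item $Y$ contains flats, and every flat has trivial stabilizer in $\G$; in particular $\G$ is not hyperbolic and does not contain $\Z^2$;
\item $Y$ has polynomial branching;
\item $\G$ has Kazhdan's property T.
\end{enumerate}
\end{theorem}

Thus flat closing already fails under polynomial branching. By (3), every action of $\G$ on a finite dimensional CAT(0) cube complex has a fixed point \cite{NR}, so the example lies outside cubical geometry. Like every cocompact triangle group, $\G$ has property RD and satisfies the Baum--Connes conjecture \cite{BP}.

\begin{corollary}\label{cor}
There is a non-hyperbolic Kazhdan group which is systolic, is biautomatic, has a finite classifying space of dimension 2, and contains no Baumslag--Solitar group. There is a non-hyperbolic group without $\Z^2$ which has a finite C(3)--T(6) presentation.
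\end{corollary}

\subsection{Self-similarity}
Most of the work goes into the following statement. Its terms are defined in Subsection~\ref{planes}; a plane is the projection of a flat to the compact quotient.

\begin{theorem}\label{core}
There is a finite non-positively curved triangle complex $X$, with a proper 3-colouring of its vertices, which admits planes but no plane with a period. The number of reduced maps from a triangle of side $r$ to $X$ is bounded by a polynomial in $r$.
\end{theorem}

We arrange that every plane in $X$ is cut into large triangles which themselves behave as faces of $X$. A period could then be divided indefinitely by the scaling ratio. This scheme is classical for tilings. The idea of obtaining it by letting a large tile verify its own description is that of the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}, who trace it back to von Neumann and G\'acs. We also use Bennett's method of computing a value and then erasing it reversibly \cite{Ben}.

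There are two obstacles. The first is the one met in \cite{KP}: a flat can fold back along any line where the complex branches. We therefore do not transport information along wires. Each piece of information is visible throughout a large triangle, \emph{except in certain convex hexagons}. The complex then branches along the sides of these hexagons, and a fold cannot turn their corners.

The second obstacle is proper to the equilateral setting. If two independent branchings cross so as to overlap in a sector of angle $\pi/3$, the link contains a cycle of length $4\pi/3$. Our hexagons do cross in this way. At such points we tie the two branchings together by the incidence relation of an affine plane, as the Heisenberg relation between root groups does in a building of type $\tilde A_2$.

The complex obtained is very large and its links are far from the M\"obius--Kantor graph. We do not settle Question~\ref{q} for the subclass of polyhedra of rank $7/4$.

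\setcounter{tocdepth}{1}
\tableofcontents

\section{Layouts}

\subsection{Planes and creases}\label{planes}
A \emph{triangle complex} is a finite complex obtained by attaching unit equilateral triangles to a graph, sides to edges. It need not be connected. It is \emph{non-positively curved} if all its links have girth at least 6. Cells are open. We write $\tau\le\sigma$ if $\tau$ is a face of $\sigma$, and $\st(\tau)$ for the union of the cells $\sigma\geq\tau$.

Let $\E$ be the plane tessellated by unit equilateral triangles, $\Lambda$ its lattice of translations, and $\Delta_r\subset\E$ a triangle of side $r$. A combinatorial map from $\E$ or $\Delta_r$ to a triangle complex $X$ is \emph{reduced} if it is injective near the midpoint of each interior edge. A \emph{plane} in $X$ is a reduced map $\E\to X$. A \emph{period} of a plane is a non-zero element of $\Lambda$ under which it is invariant.

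Suppose that $X$ is non-positively curved. A reduced map sends the link of an interior vertex to a closed path of length 6 without backtracking. This is an isometrically embedded cycle. Hence planes are local isometries and lift to flats of the universal cover \cite[II.4.14]{BH}. Conversely, a flat in a complex of dimension 2 is a union of faces and projects to a plane.

\begin{lemma}\label{row}
Let $X$ be non-positively curved, with at most $D$ triangles at each edge, and let $r\geq1$. If $\Delta_{r+1}$ is obtained from $\Delta_r$ by adding a row, then a reduced map $\Delta_r\to X$ has at most $D^3$ reduced extensions to $\Delta_{r+1}$.
\end{lemma}

\begin{proof}
Let $t_0,\dots,t_{2r}$ be the triangles of the row. Around an interior vertex, the images of four consecutive triangles determine the other two, since the link has girth greater than 4. So the image of $t_1$ determines those of $t_2,\dots,t_{2r-1}$. It remains to choose the images of $t_0$ and $t_{2r}$.
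\end{proof}

For $N$ a multiple of 3 let $T_N=\E/N\Lambda$. This torus is a simplicial complex. It covers $T_3$, and its vertices have a proper 3-colouring. A complex \emph{over} $T_N$ is a triangle complex with a combinatorial map to $T_N$. Given a combinatorial map from $\E$ or $\Delta_r$ to such a complex, an interior edge is a \emph{crease} if its two triangles have the same image in $T_N$. A map without creases is reduced, but a reduced map may have creases.

\subsection{Variables and rules}
A \emph{term} is an expression built from variables and the constants $0,1$ with five binary operations $+,-,\cdot,\delta,*$. A \emph{structure} is a finite prime field $K$ together with an arbitrary map $*:K^2\to K$, called the \emph{table}. In a structure, $\delta(x,y)$ is $1$ if $x=y$ and $0$ otherwise.

\begin{definition}
A \emph{layout} $\cL$ on $T_N$ consists of
\begin{itemize}
\item finitely many variables $\alpha$, each with a \emph{region} $U_\alpha$, which is an open union of cells of $T_N$;
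\item finitely many \emph{rules}, each an equation between terms involving at most six variables.
\end{itemize}
A variable $\alpha$ is \emph{visible} on a cell $\sigma$ if $\sigma\subset U_\alpha$. We write $V(\sigma)$ for the set of variables visible on $\sigma$. The \emph{width} of $\cL$ is the maximum of $|V(\sigma)|$. A rule is \emph{in force} on $\sigma$ if all its variables are visible on $\sigma$.
\end{definition}

A layout is a formal object which does not refer to any structure. Now fix a structure. A \emph{label} of $\sigma$ is a map $V(\sigma)\to K$ satisfying the rules in force on $\sigma$. Regions are open, so $V(\tau)\subset V(\sigma)$ for $\tau\le\sigma$, and labels restrict to labels. The labelled cells therefore form a complex $X(\cL)$ over $T_N$.

A \emph{section} over a subcomplex of $T_N$ is a choice of labels on its cells, compatible with restriction. In a section the value of a variable is locally constant on the set where it is visible.

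\subsection{Simulation}
We regard $T_{kN}$ as a subdivision of $T_N$, and we speak of \emph{fine} and \emph{coarse} cells.

\begin{definition}
Fix a structure. Let $X$ be a complex over $T_N$ and $\cL$ a layout on $T_{kN}$, with $k\geq2$. We say that $\cL$ \emph{simulates} $X$ with ratio $k$ if the following conditions hold.
\begin{enumerate}
\item[(S1)] For each coarse triangle $S$ there is a bijection between the triangles of $X$ over $S$ and the sections over $\bar S$.
\item[(S2)] Let $x,x'$ be triangles of $X$ over coarse triangles, possibly equal, having a common edge $e$. Their sections agree on $\bar e$ if and only if $x$ and $x'$ have the same edge over $e$.
\item[(S3)] Every crease of every plane in $X(\cL)$ lies over a coarse edge.
\end{enumerate}
\end{definition}

Let $b_X(r)$ be one plus the total number of reduced maps $\Delta_j\to X$ with $1\le j\le r$.

\begin{lemma}\label{sim}
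Suppose that $\cL$ simulates $X$ with ratio $k$, and that $X'=X(\cL)$ is non-positively curved.
\begin{enumerate}
\item If $\Delta_r$ maps to $X$ without creases, then $\Delta_{kr}$ maps to $X'$ without creases.
\item If a plane in $X'$ has a period of length $\ell$, then a plane in $X$ has a period of length $\ell/k$.
\item There is a constant $C$ such that $b_{X'}(r)\le C\,b_X(r/k)$ for all $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace each triangle by its section. The sections fit together by (S2).

Let $\varphi$ be a reduced map from $\E$ or $\Delta_r$ to $X'$ whose creases lie over coarse edges. Lift its projection to the torus to a map with values in $\E$. On each fine triangle this lift agrees with an isometry of $\E$. The isometries of two adjacent triangles are equal, or differ by the reflection in a coarse line. So all of them pull the coarse tessellation back to one and the same tessellation of side $k$, and the creases lie in its edges. On each of its triangles contained in the domain, $\varphi$ is a section and so defines a triangle of $X$. By (S2) these triangles form a combinatorial map $\psi$ to $X$. The map $\psi$ determines $\varphi$ on these large triangles, and it is reduced because $\varphi$ is.

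By (S3) this construction applies to planes. It is canonical, so a period of $\varphi$ is a period of $\psi$. Rescaling gives (2).

By (S3) and compactness there is a constant $R$ such that, for any reduced map $\Delta_r\to X'$, all creases at distance at least $R$ from the boundary lie over coarse edges. Apply the construction to the inner part of $\Delta_r$. For large $r$ it contains a triangle of side $kj$, parallel to $\Delta_r$ and made of large triangles, with $r-kj$ bounded. On this triangle the map is determined by a reduced map $\Delta_j\to X$. Given $j$, there are boundedly many choices for $r$ and for the position of this triangle. Lemma~\ref{row} bounds the number of extensions, and (3) follows.
\end{proof}

\subsection{Basic stars and the hub}
Let $p$ be a vertex of $\E$, with edges $e_0,\dots,e_5$ in cyclic order. A \emph{star} is defined like a layout, but on the thirteen cells of $\st(p)$. It comes in addition, for each edge $e$ and triangle $S>e$ at $p$, with an ordered list $I(e,S)$ of at most two variables of $V(S)\setminus V(e)$. Each label of $p$ has a link, which is a graph over the hexagon. The star is \emph{ample} if these links have girth at least 6 in every structure.

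An \emph{arc} is a set of at least two consecutive edges at $p$. We say that a variable \emph{occupies} an arc if its region is the union of the stars of these edges. For example, a variable whose region is a half-plane occupies an arc of two edges.

\begin{lemma}\label{arcs}
Consider a star without rules in which every variable is visible at $p$ or occupies a union of arcs. Then every cycle of length less than 6 in a link is a 4-cycle lying over a single triangle. If this triangle has edges $e_i,e_{i+1}$, then neither of $V(e_i)$, $V(e_{i+1})$ contains the other.
\end{lemma}

\begin{proof}
Links map to the hexagon, so they are bipartite. A label of a triangle is determined by its restrictions to the two edges, so there is no 2-cycle. We have $V(e_i)\subset V(e_{i-1})\cup V(e_{i+1})$, so there is no 4-cycle over $e_{i-1},e_i,e_{i+1},e_i$. Finally, if $V(e_i)\subset V(e_{i+1})$ then a label of $e_{i+1}$ has only one neighbour over $e_i$, and symmetrically.
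\end{proof}

One equation plays a special role:
\begin{equation}\tag{H}
g=g'+f\,(v_1+v_2+v_3).
\end{equation}

\begin{definition}
A star is \emph{basic} if it is ample, it has at most six variables, it has either no rule or a single rule of the form (H), and each list $I(e,S)$ consists of all of $V(S)\setminus V(e)$.
\end{definition}

Up to renaming variables there are finitely many basic stars $\cB_1,\dots,\cB_s$. From now on we consider only structures with $|K|>s$.

We combine the basic stars into a single star, the \emph{hub}. Take the disjoint union of the variables and rules of all the $\cB_j$. Add a variable $\theta$ visible everywhere. For each pair $e<S$ add two variables $\iota_{e,S,1},\iota_{e,S,2}$, visible only on $S$; they form the list $I(e,S)$ of the hub. Finally add the rules
\[
\sum_j\delta(\theta,j)=1,\qquad (1-\delta(\theta,j))\,\alpha=0,\qquad
\delta(\theta,j)\,(\iota_{e,S,i}-\alpha_{j,e,S,i})=0 .
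\]
Here $\alpha$ runs over the variables of $\cB_j$, and $\alpha_{j,e,S,i}$ is the $i$-th entry of the list $I(e,S)$ of $\cB_j$, or $0$ if there is no such entry.

Equation (H) holds when all its variables vanish. So a label of a cell of the hub amounts to an index $j$ and a label of that cell in $\cB_j$. In particular the hub is ample. On a triangle $S$ with edges $e,e'$ the rules imply
\begin{equation}\label{hubeq}
\alpha_{j,e,S,i}=\delta(\theta,j)\,\iota_{e,S,i},\qquad
\iota_{e',S,i}=\sum_j\delta(\theta,j)\,\alpha_{j,e',S,i}.
\end{equation}
Thus every variable of the hub which is visible on $S$ equals a term in $V(e)\cup I(e,S)$.

Let $h$ be the number of variables of the hub. We fix the absolute constants
\[
c=3(h+3),\qquad n_0=8c+50 .
\]

\subsection{Tame layouts}
Let $A$ be a set of variables of a layout, $\sigma$ a cell, and $W\subset A\cap V(\sigma)$. We say that $W$ \emph{determines $A$ on $\sigma$} if for each $\alpha\in A\cap V(\sigma)$ there is a term $t$ in the variables of $W$ with the following property: in every structure, $\alpha=t$ is a consequence of the rules all of whose variables lie in $A\cap V(\sigma)$.

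\begin{definition}
A layout is \emph{tame} if it satisfies the following conditions. Each rule has, up to a substitution of variables, the form (H), the form of a rule of the hub, or one of the forms
\[
\alpha=0,\quad \alpha=1,\quad\alpha=\beta,\quad\alpha=\beta\circ\gamma\quad(\circ\in\{+,-,\cdot,\delta,*\}).
\]
For each edge $e$ and triangle $S>e$ we are given a list $I(e,S)$ of at most two variables of $V(S)\setminus V(e)$. For each vertex or edge $\tau$ we are given a set $A(\tau)$ of \emph{active} variables, containing $V(\sigma)\setminus V(\tau)$ for all $\sigma>\tau$. Finally:
\begin{enumerate}
\item[(E)] For each edge $e$ we have $|A(e)|\le c$, and for each $S>e$ the set $(A(e)\cap V(e))\cup I(e,S)$ determines $A(e)$ on $S$.
\item[(V)] For each vertex $p$ we have $|A(p)|\le c+2$. A subset $B(p)\subset A(p)$, together with some of the rules among its variables and with the given lists, forms on $\st(p)$ a translate of a basic star or of the hub. For each $\sigma>p$ the set $(A(p)\cap V(p))\cup(B(p)\cap V(\sigma))$ determines $A(p)$ on $\sigma$.
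\end{enumerate}
\end{definition}

The width of a tame layout may be arbitrarily large. What matters is that only boundedly many variables are involved at any one place.

\begin{lemma}\label{npc}
If $\cL$ is tame, then $X(\cL)$ is non-positively curved in every structure.
\end{lemma}

\begin{proof}
By (V), a label of $\sigma>p$ is determined by its restrictions to $V(p)$ and to $B(p)\cap V(\sigma)$. So each link of $X(\cL)$ embeds in a link of an ample star.
\end{proof}

\section{Reducing the width}\label{reduce}

\begin{proposition}\label{compress}
Let $\cL$ be a tame layout of width $n>n_0$ on $T_N$. There is a tame layout $\cL'$ of width less than $n$ on $T_{21N}$ which simulates $X(\cL)$ in every structure.
\end{proposition}

The proof takes up this section.

\subsection{A covering by hexagons}\label{hexagons}
On a closed coarse triangle $\bar S$ with vertices $p_1,p_2,p_3$, use barycentric coordinates with $x_1+x_2+x_3=21$. The fine vertices are the integer points. To each coarse cell $\sigma$ we attach a closed set $P_\sigma\subset\st(\sigma)$, given in $\bar S$ by
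\[
P_{p_1}=\{x_1\geq11\},\qquad P_{p_1p_2}=\{x_3\le4,\ x_1\geq5,\ x_2\geq5\},\qquad P_S=\{2\le x_1,x_2,x_3\le13\},
\]
and symmetrically. Each $P_\sigma$ is a convex hexagon with angles $2\pi/3$. Two of them meet if and only if one of the two cells is a face of the other. They cover the torus: a point with all $x_i<11$ which is not in $P_S$ has, say, $x_3<2$, and then it lies in $P_{p_1p_2}$. We also use the open hexagon
\[
G_S=\{1<x_1,x_2,x_3<11\}.
\]

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x={(0.4cm,0cm)},y={(0.2cm,0.3464cm)}]
\fill[gray!20] (6,2)--(13,2)--(13,6)--(6,13)--(2,13)--(2,6)--cycle;
\draw[very thick] (0,0)--(21,0)--(0,21)--cycle;
\draw (6,2)--(13,2)--(13,6)--(6,13)--(2,13)--(2,6)--cycle;
\draw (10,0)--(0,10) (11,0)--(11,10) (0,11)--(10,11);
\draw (5,0)--(5,4)--(12,4)--(16,0);
\draw (0,5)--(4,5)--(4,12)--(0,16);
\draw (16,5)--(12,5)--(5,12)--(5,16);
\draw[densely dotted,thick] (9,1)--(11,1) (11,9)--(9,11) (1,11)--(1,9);
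\foreach \a/\b in {8/2,11/2,11/8,8/11,2/11,2/8} \fill (\a,\b) circle (2pt);
\node[left] at (0,0) {$p_1$};\node[right] at (21,0) {$p_2$};\node[above] at (0,21) {$p_3$};
\node at (7,7) {$P_S$};
\end{tikzpicture}
\caption{The hexagons in a coarse triangle. Three sides of $G_S$ are dotted; the other three lie in sides of the $P_{p_i}$. The six marked points are of type (v).}
\end{figure}

Up to permuting coordinates, the corners and crossing points of these hexagons in $\bar S$ are the following.
\begin{enumerate}
\item[(i)] $(11,10,0)$ and $(16,5,0)$: corners of $P_{p_1}$ and $P_{p_1p_2}$, bisected by a coarse edge.
\item[(ii)] $(12,5,4)$ and $(13,6,2)$: corners of $P_{p_1p_2}$ and $P_S$.
\item[(iii)] $(11,6,4)$ and $(13,5,3)$: crossings of $\partial P_{p_1p_2}$ with $\partial P_{p_1}$ and with $\partial P_S$. The sector outside both hexagons has angle $2\pi/3$.
\item[(iv)] $(11,9,1)$: a corner of $G_S$, on a side of $P_{p_1}$.
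\item[(v)] $(11,8,2)$: a crossing of $\partial P_{p_1}$ with $\partial P_S$. The sector outside both hexagons has angle $\pi/3$.
\end{enumerate}

\subsection{Construction of $\cL'$}
Call a coarse triangle \emph{full} if $n$ variables are visible on it. Choose
\begin{itemize}
\item for each vertex $p$ of a full triangle, a variable $v_p\in V(p)$ which is active neither at $p$ nor at any edge containing $p$;
\item for each edge $e$ of a full triangle, two variables in $V(e)\setminus A(e)$;
\item for each full triangle $S$, two variables $f_S,g_S\in V(S)$.
\end{itemize}
We require that the variables chosen for the faces of any one triangle, itself included, be all distinct. The choices can be made one after another. Indeed each of these cells sees at least $n-c-2$ variables. At most $7c+2$ of them are excluded as active, and at most $42$ by other choices.

For each of these cells $\sigma$, remove $P_\sigma$ from the regions of the variables chosen for it. We call $P_\sigma$ a \emph{hole} and say that it \emph{hides} these variables. Keep all the rules. For each full triangle $S$ add a new variable $g'_S$ with region $G_S$, and the rule
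\begin{equation}\label{heis}
g_S=g'_S+f_S\,(v_{p_1}+v_{p_2}+v_{p_3}).
\end{equation}
This rule is in force exactly on $G_S\setminus P_S$. We have now defined $\cL'$.

Its width is less than $n$. Indeed every fine triangle of a full triangle $S$ lies in a hole. In $P_{p_i}$ one variable is hidden and $g'_S$ is not visible. In any other hole two variables are hidden and at most one is added. No variable is added in a triangle which is not full.

\subsection{The layout $\cL'$ is tame}
A fine edge lying in a coarse edge $e$ keeps the lists and the active set of $e$. Likewise a coarse vertex $p$ keeps $A(p)$ and $B(p)$. No variable of these sets is hidden on the fine cells adjacent to the edge or vertex in question, so (E) and (V) persist there.

On a fine edge inside a coarse triangle, at most two variables become visible on passing to an adjacent fine triangle. They are the two variables hidden by a hole $P_e$ or $P_S$, or else some of $v_p,g'_S$. We put them all in the list and declare them active. Then (E) is trivial.

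It remains to check (V) at the new vertices $y$. Suppose first that $y$ lies in a coarse edge $e$, between triangles $S$ and $S'$. Let $B(y)$ consist of $I(e,S)$, $I(e,S')$ and, if $y$ is a corner of a hole, the variables hidden by that hole. Take no rule, and put $A(y)=A(e)\cup B(y)$. With a suitable numbering of the edges at $y$, these three groups of variables occupy the arcs
\[
\{e_1,e_2\},\qquad\{e_4,e_5\},\qquad\{e_5,e_0,e_1\}.
\]
The sets of variables visible on any two consecutive edges are nested. So the star is basic by Lemma~\ref{arcs}. The rest of (V) follows from (E) for $e$.

Now let $y$ lie inside a coarse triangle $S$. We take $A(y)=B(y)$. Leave aside for a moment the points of type (iv) and (v) of full triangles. At any other point let $B(y)$ consist of the variables whose region has $y$ in its boundary, and take no rule. There are at most four such variables. They occupy a single arc, except at a crossing of type (iii), where they occupy two arcs of two edges with one edge in common. Lemma~\ref{arcs} shows again that the star is basic.

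At the points of type (iv) and (v) of a full triangle, take the rule \eqref{heis} and its six variables. Write $f,g,g',v$ for $f_S,g_S,g'_S,v_{p_1}$, and put $u=v_{p_2}+v_{p_3}$. The value of $u$ is fixed by the label of $y$. Number the edges at $y$ by their directions:
\[
e_0=(1,-1,0),\quad e_1=(1,0,-1),\quad e_2=(0,1,-1),\quad e_{i+3}=-e_i .
\]
At $(11,9,1)$ the variables $f,g$ are visible at $y$, and $v$ occupies $\{e_3,e_4\}$. Wherever $g'$ is visible it is determined by the rule. So the links are those of the star with the single variable $v$, and they have girth 6.

At $(11,8,2)$ the variables $f,g$ occupy $\{e_1,e_2\}$, and $v,g'$ occupy $\{e_3,e_4\}$. By Lemma~\ref{arcs}, a short cycle can only be a 4-cycle over the triangle between $e_2$ and $e_3$. The rule is in force on that triangle, and joins $(f,g)$ to $(v,g')$ exactly when
\[
g=g'+f\,(v+u).
\]
This is the incidence relation between the points $(f,g)$ of $K^2$ and its non-vertical lines. Two distinct lines have at most one common point, so there is no 4-cycle. Hence $\cL'$ is tame.

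\subsection{Sections}
Fix a structure. A label of $S$ in $\cL$ defines a section of $\cL'$ over $\bar S$: keep the values of the old variables and, if $S$ is full, define $g'_S$ by \eqref{heis}.

Conversely take a section over $\bar S$. Each variable of $V(S)$ is hidden by at most one hole meeting $\bar S$, and the complement of a hole in $S$ is connected. So each has a single value. If $S$ is full, then $g'_S$ has a single value too, and it satisfies \eqref{heis}.

We check that these values satisfy every rule of $\cL$ in force on $S$. Seven hexagons $P_\sigma$ meet $\bar S$, and each contains a fine triangle of $S$ lying in none of the other six. Such triangles are found at the vertices of $S$, at the midpoints of its edges, and at its centre. The sets of variables hidden by the seven hexagons are disjoint, and the rule has at most six variables. So it is in force on one of these fine triangles. This proves (S1).

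The variables of $\cL'$ which are visible somewhere on $\bar e$ are exactly those of $V(e)$, since no hole covers $e$. This proves (S2).

\subsection{Creases}
Consider a plane in $X(\cL')$. Suppose that a crease lies over a fine edge $\varepsilon$, and its two triangles over a fine triangle $\sigma$. Since the plane is reduced, a label of $\varepsilon$ has two extensions to $\sigma$. So either $\varepsilon$ lies in a coarse edge, or $\varepsilon$ lies in a side of a hole and $\sigma$ is outside that hole. The sides $x_i=1$ of $G_S$ do not occur, because $g'_S$ is determined there by \eqref{heis}.

Take a vertex of the plane which is an endpoint of a crease. Its six triangles project to a closed walk of length 6 in a hexagon, and this walk changes direction exactly at the creases. So the creases cut it into an even number of runs. If no run has length 1, then there are two runs, and both have length 3 since the walk is closed. In that case the crease \emph{goes straight} through the vertex: it is continued by a crease over the opposite fine edge.

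A crease over a side of a hole cannot go straight through a corner of that hole. Indeed, by the list (i)--(ii), the opposite fine edge lies neither in a coarse edge nor in a side of a hole.

A run of length 1 is a triangle with a crease on both of its edges at the vertex. By the list (i)--(v), over the boundary of a hole this can happen only at a point of type (v), in the sector outside both holes. Say this point is $(11,8,2)$. One of the two creases lies over the edge from $(11,8,2)$ to $(11,9,1)$. It goes straight through $(11,9,1)$ and then through the corner $(11,10,0)$, which is impossible.

So there is no run of length 1 over the boundary of a hole. A crease over a side of a hole would therefore go straight until it passed through a corner. Hence there is no such crease. This proves (S3) and completes the proof of Proposition~\ref{compress}.\qed

\section{A universal layout}\label{universal}

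We now construct a single tame layout which simulates any tame layout of width at most $n_0$, once the structure has been suitably chosen. The torus carrying the simulated layout may be arbitrarily large. It will be recorded in the table.

\subsection{Names}
Let $\cL$ be a tame layout of width at most $n_0$ on $T_N$. Order its variables and number the cells of $T_N$ by positive integers. Suppose that $|K|$ exceeds these numbers. The \emph{name} of a cell of $X(\cL)$ is the element of $K^{n_0+1}$ formed by the number of the underlying cell, followed by the values of its label in order, followed by zeros.

We regard $X(\cL)$ as a complex over $T_3$. The following \emph{primary variables} are attached to $T_3$ and do not depend on $\cL$:
\begin{itemize}
\item for each cell $\sigma$, a tuple $w_\sigma$ of $n_0+1$ \emph{name variables};
\item for each vertex $p$, a copy of the variables of the hub on $\st(p)$, where the copies of $\iota_{e,S,i}$ at the two ends of $e$ are identified.
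\end{itemize}
Let $W(\sigma)$ consist of the $w_\tau$ for $\tau\le\sigma$, and of the variables of the hubs at the vertices of $\sigma$ which are visible on $\sigma$ in those hubs. For $\tau<\sigma$ define $J(\tau,\sigma)\subset W(\sigma)$ as follows. If $\tau$ is a vertex, it is the set of variables of the hub at $\tau$ visible on $\sigma$. If $\tau$ is an edge, it is $\{\iota_{\tau,\sigma,1},\iota_{\tau,\sigma,2}\}$.

A cell $x$ of $X(\cL)$ over $\sigma$ gives \emph{canonical values} to the variables of $W(\sigma)$. The tuple $w_\tau$ receives the name of the face of $x$ over $\tau$. At each vertex, the label of $x$ restricts by (V) to a label of the hub or of a basic star $\cB_j$. In the second case we view it as a label of the hub with $\theta=j$. This gives values to the hub variables. The $\iota_{e,S,i}$ receive the values of the corresponding list of $\cL$, completed by zeros, and so receive the same values from both ends of $e$. Canonical values satisfy the rules of the hubs and are compatible with passing to faces.

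\begin{lemma}\label{terms}
There are terms $t_{\sigma,\alpha}$ and finite tuples of terms $u_{\tau,\sigma}$ and $z_S$ with the following property. For every tame layout $\cL$ of width at most $n_0$ there is a structure in which:
\begin{enumerate}
\item[(a)] for $\alpha\in W(\sigma)$, the canonical values of every cell over $\sigma$ satisfy $\alpha=t_{\sigma,\alpha}(w_\sigma)$;
\item[(b)] for $\tau<\sigma$, they satisfy $w_\sigma=u_{\tau,\sigma}(w_\tau,J(\tau,\sigma))$;
\item[(c)] for each triangle $S$ of $T_3$, a tuple $w$ is the name of a triangle over $S$ if and only if $z_S(w)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{pattern} of a vertex of $T_N$ is the restriction to its star of all the data of $\cL$, up to an order-preserving renaming of variables. These data are the regions, the rules in force, the lists, the sets $A$ and $B$, and the identification in (V). At most $6n_0$ variables are visible in a star, and rules have finitely many forms. So there is a finite set of patterns, independent of $\cL$. We number them by positive integers.

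Consider one of the quantities to be computed in (a) or (b). The first coordinate $x$ of the name given as input specifies a cell of $T_N$. It therefore specifies the lifts to $T_N$ of all the cells of $T_3$ involved. If the quantity is the first coordinate of a name, it is a function $\phi(x)$. Otherwise it is given by a term $t_j$ in the input, which depends only on the pattern $j=\phi(x)$ of a suitable vertex. In case (a) this term is a coordinate or an integer. In case (b) it is supplied by (V) or (E). We choose these terms once and for all for each pattern; they are valid for every table.

Condition (c) has the same form. If $x$ numbers a triangle over $S$, we must express the rules in force on it and the vanishing of the unused coordinates. This is a bounded number of equations depending only on a pattern $\phi(x)$, and we pad them with equations $0=0$. If $x$ numbers no such triangle, we put $\phi(x)=0$ and $t_0=1$.

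We have introduced functions $\phi_1,\dots,\phi_m$, whose number is independent of $\cL$. They depend on $\cL$ and not on the table. For the required terms take, according to the case,
\[
i*x\qquad\text{or}\qquad\sum_j\delta(i*x,j)\,t_j ,
\]
where $\phi_i$ is the relevant function and integers are written as sums of ones. These terms do not depend on $\cL$. Given $\cL$, choose a large enough prime field and a table such that $i*x=\phi_i(x)$ for $1\le i\le m$.
\end{proof}

\begin{proposition}\label{univ}
There is a tame layout $\cU$ on a torus $T_{3k}$ such that $X(\cU)$ contains a triangle in every structure, and which has the following property. For every tame layout $\cL$ of width at most $n_0$, the layout $\cU$ simulates $X(\cL)$, regarded as a complex over $T_3$, in the structure given by Lemma~\ref{terms}.
\end{proposition}

\subsection{Construction of $\cU$}
Coarse cells are now those of $T_3$, and $P_\sigma$ is the hexagon of Subsection~\ref{hexagons}. By an \emph{enlargement} of a compact convex polygon we mean a small open convex polygonal neighbourhood of it, with rational vertices and sides in the three directions of $\E$. We shall choose finitely many enlargements. We choose them so that no two have sides on the same line, and none has a side on a coarse line. Then each point lies on the boundary of at most three of them. Enlargements of the $P_\sigma$ are taken so small that their closures lie in $\st(\sigma)$, and are disjoint whenever the hexagons are disjoint.

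The region of each name variable of $\sigma$ is an enlargement of $P_\sigma$ of its own. Choose one more enlargement $R_\sigma$ of $P_\sigma$ for each vertex and each edge $\sigma$. If $e$ has ends $p,p'$, then $\iota_{e,S,i}$ has region $S\cap(R_p\cup R_e\cup R_{p'})$. Every other variable of the hub at $p$ has as region the intersection of $R_p$ with its region in the hub. We include the rules of all the hubs.

Let $\alpha$ be a primary variable or the constant $0$. Let $t$ be a term in a set $W$ of primary variables, and $C$ a compact convex polygon inside $\bigcap_{\beta\in W}U_\beta$. To \emph{install the equation $\alpha=t$ on $C$}, we introduce a new variable, called a \emph{gate}, for each occurrence of a subterm in $t$. Each gate has a rule which equates it to a constant, to a variable of $W$, or to an operation applied to two earlier gates. The regions of the gates are nested enlargements of $C$. The closure of each lies in the regions of all the earlier gates and of all variables of $W$. Finally we add the rule $\alpha=\gamma$, where $\gamma$ is the last gate.

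We install the following equations from Lemma~\ref{terms}.
\begin{itemize}
\item For each edge or triangle $\sigma$, the equations (a) on $P_\sigma$.
\item For $\tau<\sigma$ and each variable $\alpha$ of $w_\sigma$, the equation (b) for $\alpha$ on $P_\tau\cap\overline{U_\alpha}$. This set lies in $P_\tau\cap\st(\sigma)$, where $w_\tau$ and $J(\tau,\sigma)$ are visible.
\item For each triangle $S$, the equations $0=z_S(w_S)$ on $P_S$.
\end{itemize}
Choose a multiple $k$ of 21 such that all regions are unions of cells of $T_{3k}$. This defines $\cU$.

On a fine triangle at a coarse vertex $p$, only $w_p$ and variables of the hub are visible. Giving $\theta$ the value 1 and all other variables the value 0 defines a label. So $X(\cU)$ always contains a triangle.

\subsection{The layout $\cU$ is tame}
A fine edge lying in a coarse edge $e$ gets the list $(\iota_{e,S,1},\iota_{e,S,2})$ on the side of $S$. All other lists are empty. At a coarse vertex, $B$ is the hub. At a fine vertex inside a coarse edge, $B$ consists of the four listed variables, which form a basic star by Lemma~\ref{arcs}. Elsewhere $B$ is empty.

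Let $y$ be a fine vertex or edge. Call a variable \emph{new} if it is visible on some fine cell $\nu>y$ but not on $y$. At most three name variables or gates are new. By the disjointness of the enlargements, all other new variables belong to one hub. If $y$ is a coarse vertex, then only variables of its hub are new, and (V) holds with $A(y)=B(y)$. Suppose that $y$ is not a coarse vertex. We show how each new variable $\alpha$ visible on $\nu$ is determined.

If $\alpha$ is a gate, its own rule expresses it in terms of at most two variables visible on $y$. Suppose that $\alpha$ is primary, and choose $\sigma$ with $y\subset P_\sigma$.

\emph{If $\sigma$ is a triangle}, then $\alpha\in W(\sigma)$. By (a), a rule equates $\alpha$ to a gate visible on $y$.

\emph{If $\sigma$ is an edge $e$}, the same holds for $\alpha\in W(e)$ by (a), and for the name variables of the two adjacent triangles by (b). In the remaining cases $\alpha$ is a hub variable and $\nu$ lies in a triangle $S>e$. If $\alpha=\iota_{e,S,i}$, then $y\subset e$ and $\alpha$ is listed. Otherwise $\nu\subset R_p\cap S$ for an end $p$ of $e$, so the rules of the hub at $p$ for $S$ are in force on $\nu$. By \eqref{hubeq} they express $\alpha$ in terms of the $\iota_{e,S,i}$ and of variables of this hub belonging to $W(e)$. Each of these is visible on $y$ or has already been dealt with.

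\emph{If $\sigma$ is a vertex $p$}, a new name variable belongs to a cell containing $p$. By (b), a rule equates it to a gate visible on $y$. A hub variable can be new only if $y$ lies in a coarse edge $e$. It is then listed, or determined through \eqref{hubeq} as before.

Let $A(y)$ consist of the variables of the one hub concerned, the at most three other new variables, and for each of these the at most two further variables used above. Then $|A(y)|\le3(h+3)=c$, and (E) and (V) hold. Note that this bound does not depend on the size of the terms of Lemma~\ref{terms}.

\subsection{End of the proof of Proposition~\ref{univ}}
Let $\cL$ and the structure be as in the statement, and let $S$ be a coarse triangle. The primary variables visible somewhere on $\bar S$ are those of $W(S)$. Each of their regions meets $\bar S$ in a connected set, and meets $P_S$.

In a section over $\bar S$ these variables therefore have single values. The rule of a gate is in force on its whole region, so by induction each gate takes the value of its subterm. The equations installed on $P_S$ now hold. By (c), $w_S$ is the name of a triangle $x$ over $S$. By (a), all variables of $W(S)$ take the canonical values of $x$.

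Conversely, take the canonical values of a triangle $x$ over $S$ and give each gate the value of its subterm. By Lemma~\ref{terms} all rules in force on $\bar S$ are satisfied. This proves (S1).

The primary variables visible somewhere on a closed coarse edge $\bar e$ are those of $W(e)$, and any gate visible there is a term in them. So the restriction to $\bar e$ of the section of $x$ depends only on the edge of $x$ over $e$. It also contains the name of that edge. This proves (S2).

Off the coarse edges the lists are empty. By (E), a label of a fine edge there has at most one extension to each adjacent fine triangle. This proves (S3).\qed

\section{Proof of Theorem \ref{core}}

Put $\cL_0=\cU$. Repeated use of Proposition~\ref{compress} gives tame layouts $\cL_0,\cL_1,\dots,\cL_m$, where $\cL_m$ has width at most $n_0$ and $\cL_{i+1}$ simulates $X(\cL_i)$ in every structure. No structure has been chosen so far. We now take the one which Lemma~\ref{terms} provides for $\cL_m$, and we set
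\[
X=X(\cL_m).
\]
This complex is non-positively curved by Lemma~\ref{npc}. It inherits a 3-colouring from the torus.

By Proposition~\ref{univ}, the layout $\cL_0$ simulates $X$. So in the sequence
\[
X,\ X(\cL_0),\ X(\cL_1),\ \dots,\ X(\cL_m)=X
\]
each complex is simulated by the layout of the next one. Let $\lambda=21^mk>1$ be the product of the ratios. We apply the three parts of Lemma~\ref{sim} along this sequence.

The complex $X(\cL_0)$ contains a triangle. By (1), arbitrarily large triangles map to $X$ without creases. Since $X$ is finite, a diagonal argument gives a plane in $X$.

If some plane in $X$ has a period of length $\ell$, then by (2) some plane in $X$ has a period of length $\ell/\lambda^j$, for every $j$. This is impossible, since periods have length at least 1.

By (3) there is a constant $C$ such that $b_X(r)\le C\,b_X(r/\lambda)$ for all $r$. So $b_X$ is bounded by a polynomial.\qed

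\section{Proof of Theorem \ref{main}}

We add triangles to $X$ so as to turn its links into expanders, without creating any new 6-cycle. The use of random triangles to obtain property T is due to \.Zuk \cite{Zuk2}. We need two known results.

\begin{itemize}
\item \emph{The spectral criterion} \cite{Zuk,BS}. Let a group act properly and cocompactly on a contractible simplicial complex of dimension 2. Suppose that each link is connected and that the first non-zero eigenvalue of its normalized Laplacian exceeds $1/2$. Then the group has property T.
\item \emph{Random lifts} \cite{BC}. Fix $d\geq3$, and join two sets of $n$ points by $d$ independent uniform perfect matchings. With probability tending to 1 as $n\to\infty$, the second largest adjacency eigenvalue of this graph is at most $2\sqrt{d-1}+o(1)$, hence at most $2\sqrt d$.
\end{itemize}

\subsection{Completion of the links}
Let $X$ be given by Theorem~\ref{core}, with at most $D$ triangles at each edge. The \emph{type} of an edge is the colour missing from its ends. Fix $d$ so large that
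\begin{equation}\label{gap}
\frac{d-2\sqrt d-2}{d+D}>\frac12 .
\end{equation}

Define a complex $Z$ with three vertices $o_1,o_2,o_3$ as follows. For $i=1,2,3$ there are edges $(i,a)$, $1\le a\le n$, of type $i$, joining the two vertices other than $o_i$. Take independent uniform permutations $\pi_{i,j}$ of $\{1,\dots,n\}$, for $1\le i\le3$ and $1\le j\le d$. For each pair $(j,a)$ attach a triangle with sides $(i,\pi_{i,j}(a))$, $i=1,2,3$. Each of the three links is a union of $d$ independent uniform perfect matchings.

Let $\mathcal G$ be the incidence graph between the edges and the triangles of $Z$. It is a random $n$-fold cover of $K_{3,d}$. A fixed graph with more edges than vertices occurs in it with probability $O(1/n)$, as one sees by computing the expected number of copies. So for large $n$ we can choose the permutations such that the three links satisfy the eigenvalue bound, and such that distinct cycles of length at most 12 in $\mathcal G$ are at distance more than 2.

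Delete one triangle from each of these cycles, and call the resulting complex $Z'$. Each edge has lost at most one triangle, and the links of $Z'$ have no cycle of length at most 6.

The degrees in $\mathcal G$ do not depend on $n$. So for large $n$ we can assign to the edges of $X$ edges of $Z'$ of the same types, at pairwise distance more than 12 in $\mathcal G$. Glue each edge of $X$ to the edge assigned to it, and each vertex of colour $i$ to $o_i$. We obtain a connected triangle complex $\hat X$. Its link at $o_i$ is the link of $Z'$ with the links of $X$ at the vertices of colour $i$ attached along pairwise distant vertices.

\begin{lemma}\label{short}
Every cycle of length at most 6 in a link of $\hat X$ lies in a link of $X$.
\end{lemma}

\begin{proof}
Suppose that the cycle uses a corner of a triangle of $Z'$. If it passes through at most one edge of $X$, then it lies in a link of $Z'$. Otherwise it contains a path in a link of $Z'$ between two distinct edges of $X$, which are then at distance at most 12 in $\mathcal G$. Both cases are excluded.
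\end{proof}

\subsection{Conclusion}
By Lemma~\ref{short}, the complex $\hat X$ is non-positively curved. Let $Y$ be its universal cover and $\G=\pi_1(\hat X)$. The complex $Y$ is CAT(0). It is simplicial, because its closed cells are convex and so are determined by their vertices. Each edge lies in at least $d-1$ triangles.

The combinatorial Laplacian of a link of $Z$ has second smallest eigenvalue at least $d-2\sqrt d$. Deleting a matching lowers this eigenvalue by at most 2, and adding edges does not lower it. So the links of $\hat X$ are connected, and $Y$ is a triangle polyhedron. Their degrees are at most $d+D$, so the first non-zero eigenvalue of the normalized Laplacian is at least the left side of \eqref{gap}. The spectral criterion gives (3).

By Lemma~\ref{short} again, the planes of $\hat X$ are exactly the images of the planes of $X$. Hence $Y$ contains flats and $\G$ is not hyperbolic. Suppose that $\gamma\neq1$ in $\G$ preserves a flat. It has no fixed point, so $\gamma^2$ acts on the flat as a non-trivial translation. This is a period of a plane of $X$, contrary to Theorem~\ref{core}. So all flats have trivial stabilizer, and the flat torus theorem shows that $\G$ does not contain $\Z^2$. This proves (1).

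A flat equilateral triangle in $Y$ with a given simplicial base of length $r$ is determined by its projection, which is a reduced map $\Delta_r\to\hat X$. Let $r\geq4$, and remove a row along each side. All the remaining vertices are interior to $\Delta_r$, so by Lemma~\ref{short} we obtain a reduced map $\Delta_{r-3}\to X$. By Lemma~\ref{row} there are at most $(d+D)^9\,b_X(r)$ flat triangles on the given base. This proves (2).\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
The complex $\hat X$ is a classifying space for $\G$. The complex $Y$ is simply connected and its links have girth at least 6. So it is systolic, and $\G$ is biautomatic \cite{JS}. A CAT(0) group contains no $BS(m,n)$ with $|m|\ne|n|$ \cite[III.$\Gamma$.1.1]{BH}, and the other Baumslag--Solitar groups contain $\Z^2$.

Identifying the three vertices of $\hat X$ gives a presentation of $\G*F_2$ with relators of length 3, whose link has girth at least 6. This is a C(3)--T(6) presentation. The group $\G*F_2$ is not hyperbolic, and it contains no $\Z^2$ by the Kurosh subgroup theorem.
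\end{proof}

\end{document}
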